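\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Dsg}{\mathrm D_{\mathrm{sg}}}
\newcommand{\Db}{\mathrm D^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\add}{add}
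\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Singularity categories of surface singularities]{Singularity categories determine cyclic quotient surface singularities, but not rational ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex rational surface singularity is called nodal here if each exceptional curve of its minimal resolution either meets fewer curves than minus its self-intersection number, or is a $(-2)$-curve meeting exactly two. Every cyclic quotient singularity is nodal. We prove that two nodal singularities have equivalent singularity categories if and only if their weighted dual graphs are isomorphic. In particular, the triangulated singularity category determines a cyclic quotient surface singularity up to isomorphism. We also prove that the singularity category of any rational surface singularity with reduced fundamental cycle depends only on the dual graph. This gives families of non-isomorphic normal surface singularities, with arbitrarily many moduli, whose singularity categories are all equivalent. The dual graph is recovered from the atoms and trails of a talented monoid.
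\end{abstract}

\maketitle

\section{Introduction}

The \emph{singularity category} of a noetherian ring $R$, introduced by Buchweitz \cite{Bu} and Orlov \cite{Or}, is the Verdier quotient $\Dsg(R)=\Db(\md R)/\per R$. The \emph{reconstruction problem} asks whether an isolated singularity of given dimension is determined by this category. The dimension has to be fixed because of Kn\"orrer periodicity. For hypersurfaces the answer is positive if the dg enhancement is retained: this is a theorem of Hua and Keller \cite{HK}, and Kalck \cite{Ka2} classified the quasi-equivalences across dimensions.

Much less is known for singularities that are not Gorenstein. The first examples to consider are the cyclic quotient surface singularities
\[
R_{r,a}=\C[[x,y]]^{\mu_r},\qquad \zeta\cdot(x,y)=(\zeta x,\zeta^ay),\qquad 0<a<r,\quad \gcd(r,a)=1,
\]
and, more generally, rational surface singularities. Iyama, Kalck, Wemyss and Yang \cite{IKWY} found inside $\Dsg(R)$ the singularity categories of the rational double points defined by the $(-2)$-curves. Kalck and Karmazyn \cite{KK} proved that $\Dsg(R_{r,a})$ is the singularity category of an explicit local algebra $K_{r,a}$ of dimension $r$. Kalck \cite{Ka1} found an equivalence between $\Dsg(R_{4,1})$ and the singularity category of a threefold. The Grothendieck group of $\Dsg(R_{r,a})$ is $\Z/r$, so the category determines $r$. To our knowledge, two questions have remained open. Does $\Dsg(R_{r,a})$ determine $R_{r,a}$? Is every rational surface singularity determined by its singularity category?

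We show that the first answer is yes and the second is no. Both follow from one classification. For \emph{nodal} singularities (Definition \ref{def:nodal}), a class that contains all cyclic quotients, the weighted dual graph is a complete invariant of the singularity category (Theorem \ref{main}). By Neumann's theorem \cite{Ne}, this says that the category carries exactly the same information as the oriented link. No dg enhancement is needed, and an additive equivalence commuting with the shift already forces the graphs to agree.

The method comes from the work of Do, Hazrat and Nam \cite{DHN} on Williams' conjecture for graphs of Gelfand--Kirillov dimension three, continued in \cite{ADN}. They bring a graph to a normal form and use the atoms of its talented monoid \cite{HL} to locate its cycles. They then show that the trails leaving a source cycle, counted modulo the periods, are invariants of the monoid. Singularity categories enter that theory through algebras with radical square zero \cite{Ch,Sm,CY}, for which singular equivalence is now known to be strong shift equivalence, by \cite{CY} and the theorem of Bilich and Dor-On \cite{BD}.

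In our setting the objects of $\Dsg(R)$ also form a talented monoid, but this monoid is too coarse (Example \ref{ex}). We therefore use the monoid of finitely presented \emph{functors} on $\Dsg(R)$. It is the talented monoid of a larger graph, which contains source cycles of length one or two, with trails running from them to the projective functors. The atoms of a quotient monoid locate these cycles. The trail counts, together with the syzygy operator, give a rational matrix whose inverse displays the dual graph.

Other ingredients are taken from earlier work. These are the tilting bundle of Van den Bergh \cite{VdB} and Wemyss \cite{We}, the dg quotient of Kalck and Yang \cite{KY} (see also \cite{Bo}), and the description of a singularity category as a limit along syzygies \cite{KV,Ch}. Proposition \ref{limit} is a dg form of the description of syzygies by special modules in \cite{IW}. We do not decide whether the dual graph can be recovered for singularities that are not nodal.

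Section \ref{sec2} collects the background. In Section \ref{sec3} we give a normal form for $\Dsg(R)$ when the fundamental cycle is reduced (Theorem \ref{normal}) and compute the dynamics of the shift. In Section \ref{sec4} we find the atoms and count the trails. We then prove the classification (Theorem \ref{main}) and answer the two questions (Corollaries \ref{cor1} and \ref{cor2}).

Algebras are over $\C$, modules are right modules, and paths are composed from left to right.

\section{Preliminaries: monoids, singularities and dg algebras}\label{sec2}

\subsection{Talented monoids and limits of categories}\label{ss:monoid}

The \emph{talented monoid} of a row-finite graph without sinks is the commutative monoid with generators $v(a)$, for $v$ a vertex and $a\in\Z$, and relations $v(a)=\sum_{s(e)=v}r(e)(a+1)$. It is the direct limit of free commutative monoids along the adjacency matrix, so it is cancellative. An \emph{atom} of a monoid is a nonzero element that is not a sum of two nonzero elements. The quotient by an order ideal identifies $x$ and $y$ when $x+x'=y+y'$ for some $x',y'$ in the ideal.

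Let $\Phi$ be an additive endofunctor of a Krull--Schmidt category $\mathcal C$. The category $\varinjlim(\mathcal C,\Phi)$ has objects $(F,a)$, with $F\in\mathcal C$ and $a\in\Z$, and
\[
\Hom\big((F,a),(F',b)\big)=\varinjlim_c\Hom(\Phi^{c-a}F,\Phi^{c-b}F').
\]
We write $F$ for $(F,0)$. The category has an autoequivalence $q$, given by $q(F,a)=(F,a-1)\cong(\Phi F,a)$. Its monoid of isomorphism classes is the direct limit, along $\Phi$, of the free monoid on the indecomposables of $\mathcal C$. If $\Phi$ kills no nonzero object, this is a talented monoid. The vertices of the graph are the indecomposables, and there is one edge $F\to F'$ for each summand $F'$ of $\Phi F$.

\subsection{Rational surface singularities}

A \emph{rational surface singularity} is a non-regular complete local normal $\C$-algebra $R$ of dimension two, with residue field $\C$, whose minimal resolution $Y$ has $H^1(Y,\cO_Y)=0$. The exceptional curves $E_1,\dots,E_n$ are smooth and rational, and they meet transversally in a tree \cite{Ar2}. The \emph{dual graph} $\Gamma$ is this tree with the weights $\alpha_i=-E_i^2\ge2$. We write $i\sim l$ for adjacency, $d_i$ for the valency of $i$, and $M$ for the negative of the intersection matrix. Put
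\[
v_i=\alpha_i-d_i,\qquad m=\sum_iv_i .
\]
The fundamental cycle is \emph{reduced} exactly when all $v_i\geq0$, and then $m$ is the multiplicity of $R$. In this case we call $i$ a \emph{junction} if $v_i>0$. Every vertex of valency at most one is a junction.

\begin{theorem}[{\cite[\S3.5]{VdB}, \cite[\S3]{We}}]\label{tilt}
There is a basic module-finite $R$-algebra $\Lambda$ of finite global dimension, with a complete set of primitive orthogonal idempotents $e_0,\dots,e_n$, such that $e_0\Lambda e_0=R$ and $\Lambda/\Lambda e_0\Lambda$ is finite-dimensional. There is a triangle equivalence $\Db(\operatorname{coh}Y)\simeq\Db(\md\Lambda)$ taking $\cO_i:=\cO_{E_i}(-1)$ to the simple module $S_i$, for $1\le i\le n$.
\end{theorem}

\begin{lemma}\label{ext}
The nonzero groups $\Ext^p_Y(\cO_i,\cO_l)$ are $\Hom(\cO_i,\cO_i)=\C$, the groups $\Ext^1(\cO_i,\cO_l)=\C$ for $i\sim l$, and
\[
\Ext^2(\cO_i,\cO_i)=H^0(E_i,\omega_Y|_{E_i})^*\cong H^0(\mathbb P^1,\cO(\alpha_i-2))^*.
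\]
For $i\sim l$, the composite of nonzero classes $\cO_i\to\cO_l[1]\to\cO_i[2]$ is a nonzero multiple of evaluation at the point $E_i\cap E_l$.
\end{lemma}

\begin{proof}
The local Ext sheaves from $\cO_i$ to itself are $\cO_{E_i}$ in degree $0$ and the normal bundle in degree $1$. For $l\ne i$ the only one is the structure sheaf of $E_i\cap E_l$, in degree $1$. This and Serre duality give the list.

Let $\xi\colon\cO_i\to\cO_l[1]$ and $\eta\colon\cO_l\to\cO_i[1]$ be nonzero, and let $s\in\Hom(\cO_i,\cO_i\otimes\omega_Y)$. The value of the composite on $s$ is the Serre pairing of $\xi$ with $s\eta\in\Ext^1(\cO_l,\cO_i\otimes\omega_Y)$. The last group is a one-dimensional stalk at $E_i\cap E_l$. So $s\eta\neq0$ exactly when $s$ does not vanish at that point.
\end{proof}

\subsection{Non-positive dg algebras}

Let $S=\C^n$, with primitive idempotents $e_i$ and simple modules $S_i$. Call a dg algebra $B$ over $S$ \emph{admissible} if it is concentrated in degrees $\le0$, the algebra $H^0(B)$ is finite-dimensional with semisimple quotient $S$, and $S$ is a perfect $B$-module. We then put
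\[
\cT(B)=\per B/\thick(S),\qquad \Tor^B_p=H^{-p}(S\otimes^{\mathbf L}_BS).
\]
The space $\Tor^B_p$ is dual to $\Ext^p_B(S,S)$.

\begin{lemma}\label{basic}
Let $B$ be admissible and let $G$ be a perfect $B$-module.

$(1)$ Each $H^p(G)$ is finite-dimensional, and the truncations of $G$ are perfect.

$(2)$ $G$ is an iterated extension of shifts of the modules $e_iB$. If $\Ext^p(G,S)=0$ for all $p\ne a$, then $G\cong P[a]$ with $P\in\add B$.
\end{lemma}

\begin{proof}
The top cohomology of a perfect module is finitely generated over $H^0(B)$. It is therefore finite-dimensional, and hence perfect. Truncating repeatedly gives (1).

If the top cohomology of $G\neq0$ is in degree $-a$, choose $P[a]\to G$, with $P\in\add B$, inducing a projective cover of it. This map is bijective on $\Ext^a(-,S)$, which is nonzero. So passing to the cone removes $\Ext^a(G,S)$ and leaves the other Ext groups unchanged. Induction on $\dim\Ext^*(G,S)$ gives (2).
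\end{proof}

\begin{lemma}\label{compare}
Let $f\colon B'\to B$ be a homomorphism of admissible dg algebras over $S$, with $H^0(f)$ surjective. Suppose that $p\ge1$ and that $\cone f$ has no cohomology in degrees $>-p$. Let $\overline C$ be the top of the $H^0(B')$-bimodule $C=H^{-p}(\cone f)$. Then there is an exact sequence of $S$-bimodules
\[
\Tor^{B'}_{p+1}\to\Tor^B_{p+1}\to\overline C\to\Tor_p^{B'}\to\Tor^B_p .
\]
\end{lemma}

\begin{proof}
Let $G$ be the fibre of the multiplication map $S\otimes^{\mathbf L}_{B'}B\to S$. Over $B'$ this map is a retraction of $S\otimes^{\mathbf L}_{B'}f$, so $G\cong S\otimes^{\mathbf L}_{B'}\cone f$ as a $B'$-module. Hence $G\otimes^{\mathbf L}_BS$ has no cohomology in degrees $>-p$, and its cohomology in degree $-p$ is $\overline C$. Now take cohomology in the triangle $G\otimes^{\mathbf L}_BS\to S\otimes^{\mathbf L}_{B'}S\to S\otimes^{\mathbf L}_BS$.
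\end{proof}

The next statement is essentially due to Kalck and Yang \cite{KY}.

\begin{prop}\label{quotient}
For every rational surface singularity $R$ there is an admissible dg algebra $B$ such that $\Dsg(R)\simeq\cT(B)$ and $\Ext^*_B(S,S)\cong\Ext^*_Y(\bigoplus\cO_i,\bigoplus\cO_i)$ as graded algebras over $S$.
\end{prop}

\begin{proof}
Adjoin to $\Lambda$ a free generator $h=e_0he_0$ of degree $-1$ with $dh=e_0$, and let $B$ be the corner at $e_1+\dots+e_n$. We use three properties of this dg quotient \cite{Dr}, \cite[\S2]{KY}. First, $H^0(B)=\Lambda/\Lambda e_0\Lambda$. Second, $\mathrm D(B)$ is the full subcategory of $\mathrm D(\Lambda)$ of complexes whose cohomology is killed by $e_0$. Third, the left adjoint of this inclusion induces a fully faithful functor $\per\Lambda/\thick(e_0\Lambda)\to\per B$, which sends $e_i\Lambda$ to $e_iB$ and $S_i$ to $S_i$.

It follows that $B$ is admissible and has the stated Ext algebra. The last functor is an equivalence by Lemma \ref{basic}(2). Finally, $G\mapsto Ge_0$ identifies $\per\Lambda/\thick(S)$ with $\Db(\md R)$ and sends $e_0\Lambda$ to $R$. Hence $\Dsg(R)\simeq\per\Lambda/\thick(e_0\Lambda,S)\simeq\cT(B)$.
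\end{proof}

\subsection{Preprojective algebras of type $A$}\label{ss:pre}

Let $\Pi=\Pi(\ell)$ be the path algebra of the doubled path with vertices $1,\dots,\ell$, modulo the following relations. The two $2$-cycles at each inner vertex are equal, and the $2$-cycle at each end is zero. Thus $\Pi(1)=\C$. Let $V$ be the span of the arrows.

The algebra $\Pi$ is self-injective. The standard beginning of its bimodule resolution, with tensor products over $\C^\ell$, extends to an exact sequence
\begin{equation}\label{res}
0\to\Pi_\nu\to\Pi\otimes\Pi\to\Pi\otimes V\otimes\Pi\to\Pi\otimes\Pi\to\Pi\to0 .
\end{equation}
Here $\Pi_\nu$ is $\Pi$ twisted by an automorphism that sends $e_t$ to $e_{\ell+1-t}$ and whose square is inner; see \cite{ES} and \cite[\S4]{BBK}. We write $\nu=-\otimes_\Pi\Pi_\nu$. If $F$ has dimension vector $f=(f_1,\dots,f_\ell)$, then $\nu F$ has the reversed vector $\bar f$, and $\nu^2F\cong F$.

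\section{The dynamics of singularities with reduced fundamental cycle}\label{sec3}

Throughout this section $R$ has reduced fundamental cycle and dual graph $\Gamma$. We first replace the dg algebra of Proposition \ref{quotient} by a normal form that depends only on $\Gamma$. We then compute the shift functor.

\begin{deff}
For each ordered pair $i\sim l$ take an arrow $a_{il}\colon i\to l$ of degree $0$, and put $c_{il}=a_{il}a_{li}$. At each vertex $i$ take $\alpha_i-1$ loops of degree $-1$, with the following differentials.
\begin{itemize}
\item If $v_i>0$, there is one loop with differential $c_{il}$ for each $l\sim i$, and there are $v_i-1$ loops with differential $0$.
\item If $v_i=0$ and the neighbours of $i$ are $l_1,\dots,l_{d_i}$, the differentials are $c_{il_s}-c_{il_{s+1}}$ for $1\le s<d_i$.
\end{itemize}
Let $B_\Gamma$ be the resulting dg path algebra. Let $B^\flat_\Gamma$ be the subalgebra obtained by omitting the loops with differential $0$. Put $U=H^0(B_\Gamma)=H^0(B_\Gamma^\flat)$ and $X=H^{-1}(B_\Gamma)$.
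\end{deff}

Let $\gamma_{il}\in U$ be the shortest path from $i$ to $l$. Let $N_{il}-1$ be the distance from the segment $[i,l]$ of $\Gamma$ to the set of junctions. All $2$-cycles at $i$ have the same class $x_i\in U$, which is zero if $i$ is a junction; for $n=1$ we put $x_1=0$. The element $x=\sum x_i$ is central, because $c_{il}a_{il}=a_{il}c_{li}$. Let $V_0$ and $V_1$ be the spans of the arrows and of the loops.

\begin{lemma}\label{U}
$(1)$ The elements $x^c\gamma_{il}$ with $0\le c<N_{il}$ form a basis of $e_iUe_l$. In particular $e_wUe_w=\C$ for every junction $w$.

$(2)$ $B_\Gamma$ and $B_\Gamma^\flat$ are admissible. For each of them, $\Tor_1$ and $\Tor_2$ have the arrows and the loops as bases, and $\Tor_p=0$ for $p>2$. For $B^\flat_\Gamma$, the space $\Ext^2(S,S)$ is spanned by products of classes of degree one.

$(3)$ $X$ is the kernel of the bimodule map
\[
\partial\colon U\otimes_SV_1\otimes_SU\to U\otimes_SV_0\otimes_SU
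\]
that sends a loop with differential $\sum\pm aa'$ to $\sum\pm(1\otimes a\otimes a'+a\otimes a'\otimes1)$.
\end{lemma}

\begin{proof}
(1) Removing backtracks shows that every path equals some $x^c\gamma_{il}$. If $w$ is a junction nearest to $[i,l]$, then $x^{N_{il}}\gamma_{il}=\gamma_{iw}x_w\gamma_{wl}=0$. So the listed elements span.

Let $d(i,l)$ denote distance in $\Gamma$, and let $E_{il}$ be matrix units. Consider the subalgebra of $M_n(\C[z])$ spanned by the $z^{d(i,l)+2c}E_{il}$ with $c\ge0$. The ideal generated by the $z^2E_{ww}$, for $w$ a junction, is spanned by those with $c\ge N_{il}$. The assignment $a_{il}\mapsto zE_{il}$ maps $U$ to the quotient, and this proves independence.

(2) Use the standard bimodule resolution of a dg path algebra. It shows that $S$ is perfect and gives the Tor groups, since the differential is quadratic. The product $\Ext^1\otimes\Ext^1\to\Ext^2$ is dual, up to sign, to the differential on the loops. This differential is injective for $B_\Gamma^\flat$.

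(3) The same resolution represents $U\otimes^{\mathbf L}_{B_\Gamma}U$ by a complex in degrees $-2,-1,0$ whose first map is $\partial$. The triangle $\tau_{\le-1}B_\Gamma\to B_\Gamma\to U$ gives $H^{-2}(U\otimes^{\mathbf L}_{B_\Gamma}U)\cong X$.
\end{proof}

\begin{theorem}\label{normal}
If $R$ has reduced fundamental cycle and dual graph $\Gamma$, then there is a $\C$-linear triangle equivalence $\Dsg(R)\simeq\cT(B_\Gamma)$.
\end{theorem}

\begin{proof}
Let $B$ be as in Proposition \ref{quotient}, and put $U'=H^0(B)$ and $J=\rad U'$. We construct a quasi-isomorphism $B_\Gamma\to B$ in three steps.

\emph{Step 1: there is a homomorphism $f\colon B_\Gamma^\flat\to B$ with $H^0(f)$ surjective.}
The map $\Ext^p_{U'}(S,S)\to\Ext^p_B(S,S)$ is bijective for $p=1$ and injective for $p=2$. By Lemma \ref{ext}, $U'$ is generated over $S$ by elements $b_{il}\in e_iJe_l$, one for each pair $i\sim l$. The space $e_i(J^2/J^3)e_i$ is dual to the kernel of the product
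\[
\bigoplus_{l\sim i}\Ext^1(S_i,S_l)\otimes\Ext^1(S_l,S_i)\to\Ext^2(S_i,S_i).
\]
This kernel is the space of linear relations among the evaluations of $H^0(\mathbb P^1,\cO(\alpha_i-2))$ at $d_i$ distinct points. Any $\alpha_i-1$ such evaluations are independent. So if $v_i>0$, every $b_{il}b_{li}$ lies in $J^3$. If $v_i=0$, there is a single relation, and it involves all the points. In that case $e_i(J^2/J^3)e_i$ is one-dimensional and each $b_{il}b_{li}$ spans it.

Now remove backtracks in the associated graded algebra of $U'$. Every closed path at $i$ becomes a multiple of a power of a $2$-cycle at $i$. Hence $e_iJe_i=0$ at a junction. At any other vertex, $e_iU'e_i$ is generated by any one of the $2$-cycles, and two of them differ by a unit.

Root $\Gamma$ at a junction and treat the vertices in order of distance from the root. Let $i$ have $v_i=0$ and parent $l_0$. For each child $l$, multiply $b_{il}$ on the left by a unit of $e_iU'e_i$ so that $b_{il}b_{li}=b_{il_0}b_{l_0i}$. This does not alter the $2$-cycles at earlier vertices. At the end the $b_{il}$ satisfy the relations of $U$. We may therefore lift them to $B^0$ and choose images of the loops in $B^{-1}$, which defines $f$.

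\emph{Step 2: $f$ extends to $B_\Gamma$, with cone in degrees $\le-2$.}
The map $f$ is bijective on $\Tor_1$. It is surjective on $\Ext^2$ by Lemma \ref{U}(2), hence injective on $\Tor_2$. Apply Lemma \ref{compare} with $p=1$. It identifies the top $\overline C$ of $C=H^{-1}(\cone f)$ with the cokernel on $\Tor_2$. By Lemma \ref{ext},
\[
\overline C=\bigoplus_{w\text{ junction}}e_w\overline Ce_w,\qquad \dim e_w\overline Ce_w=\alpha_w-1-d_w=v_w-1 .
\]
The ideal $\ker H^0(f)$ is a quotient of $C$. So it is generated by elements of the spaces $e_w(\rad U)e_w$, and these are zero by Lemma \ref{U}(1). Thus $H^0(f)$ is bijective and $C=\operatorname{coker}H^{-1}(f)$.

Send the $v_w-1$ remaining loops at $w$ to cycles in $e_wB^{-1}e_w$ that represent a basis of $e_w\overline Ce_w$. The extended map $g\colon B_\Gamma\to B$ is bijective on $H^0$. It is surjective on $H^{-1}$ by Nakayama's lemma.

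\emph{Step 3: $g$ is a quasi-isomorphism.}
Lemma \ref{compare} with $p=1$ shows that $g$ is surjective on $\Tor_2$. The dimensions agree, so it is bijective there. Both algebras have $\Tor_p=0$ for $p>2$. Applying Lemma \ref{compare} for $p=2,3,\dots$ in turn, we find that each $H^{-p}(\cone g)$ has zero top, and so is zero.
\end{proof}

Every equivalence used above is induced by dg functors. So the dg singularity category also depends only on $\Gamma$.

Put $\Phi=-\otimes_UX$ and $P_i=e_iU$. We identify $\Z^n$ with the free abelian group on $P_1,\dots,P_n$.

\begin{prop}\label{limit}
The functor $\Phi$ preserves $\proj U$. There is an equivalence of additive categories $\varinjlim(\proj U,\Phi)\simeq\cT(B_\Gamma)$ under which $q$ corresponds to $[-1]$. The multiplicity of $P_l$ in $\Phi P_i$ is the $(i,l)$ entry of $A=NM-1$.
\end{prop}

\begin{proof}
Let $G$ be perfect, with $\Ext^p(G,S)=0$ for $p>a$. The module $\tau_{>-a}G$ is built from modules $S_i[b]$ with $b\le a-1$. Since $\Ext^{>2}(S,S)=0$, we get $\Ext^{p+1}(\tau_{>-a}G,S)=0$ for $p>a$. Hence $\Ext^p(\tau_{\le-a}G,S)=0$ for $p\neq a$. By Lemma \ref{basic}, $\tau_{\le-a}G\in(\add B_\Gamma)[a]$.

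It follows that every object of $\cT(B_\Gamma)$ is a shift of an object of $\add B_\Gamma$. It also follows that $P\mapsto(\tau_{\le-1}P)[-1]$ is an endofunctor of $\add B_\Gamma$. The equivalence $H^0\colon\add B_\Gamma\to\proj U$ turns this endofunctor into $\Phi$, because $H^{-1}(P)=H^0(P)\otimes_UX$.

For a fixed object of $\thick(S)$, there are no nonzero maps to it from $\tau_{\le-a}G$ once $a$ is large. So the maps $\tau_{\le-a}G\to G$ are cofinal among the denominators of the Verdier quotient, and
\[
\Hom_{\cT(B_\Gamma)}(G,G')=\varinjlim_a\Hom(\tau_{\le-a}G,\tau_{\le-a}G').
\]
Thus $(H^0(P),a)\mapsto P[a]$ is the required equivalence.

Finally, apply the Euler form $\chi(-,S_l)$ to the triangle $\tau_{\le-1}e_iB_\Gamma\to e_iB_\Gamma\to P_i$. The module $P_i$ has dimension vector $(N_{ij})_j$, and $\chi(S_j,S_l)=M_{jl}$. We obtain $\delta_{il}=-A_{il}+(NM)_{il}$.
\end{proof}

We write $\Delta=\varinjlim(\Z^n,A)$. It is the group completion of the monoid of isomorphism classes of $\Dsg(R)$, and the shift $[-1]$ acts on it as $q$.

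\begin{deff}\label{def:nodal}
The graph $\Gamma$, and the singularity $R$, are \emph{nodal} if every vertex satisfies $\alpha_i>d_i$ or $\alpha_i=d_i=2$.

A \emph{long string} of a nodal graph is a segment joining two distinct junctions and containing no other junction. We also attach to each junction $w$ a set of $v_w-1$ \emph{short strings}, each having $w$ as its only vertex. The number of vertices of a string $\sigma$ is denoted by $\ell(\sigma)$.
\end{deff}

The junctions and the long strings are the vertices and edges of a tree. So there are $m-1$ strings in all.

Let $\Gamma$ be nodal. Let $e_\sigma$ be the sum of the idempotents on a string $\sigma$, and put $\Pi_\sigma=e_\sigma Ue_\sigma$. The junctions nearest to the vertices of $\sigma$ are its ends. So Lemma \ref{U}(1) gives $\Pi_\sigma\cong\Pi(\ell(\sigma))$. Define
\[
\Res_\sigma F=Fe_\sigma,\qquad\Ind_\sigma F=F\otimes_{\Pi_\sigma}e_\sigma U .
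\]
Then $\Ind_\sigma$ is left adjoint to $\Res_\sigma$, and $\Res_\sigma\Ind_\sigma\cong\mathrm{id}$.

An \emph{orientation} of a long string is a numbering $1,\dots,\ell$ of its vertices from one end to the other. It divides the junctions into a negative side, containing the end $1$, and a positive side, containing the end $\ell$. Put $Z=\sum_wv_wP_w$, and write $Z=Z_\sigma^-+Z_\sigma^+$ according to the two sides. Define
\[
W_\sigma^-=Z^-_\sigma-P_1,\qquad W^+_\sigma=Z_\sigma^+-P_\ell .
\]
We regard these as projective modules as well as elements of $\Z^n$.

\begin{lemma}\label{phi}
Let $\Gamma$ be nodal.

$(1)$ $\Res_\sigma$ and $\Ind_\sigma$ are exact and preserve projectives. For $\sigma'\ne\sigma$, the functor $\Res_{\sigma'}\Ind_\sigma$ takes only projective values.

$(2)$ $\Phi\cong\bigoplus_\sigma\Ind_\sigma\nu\Res_\sigma$, where the sum is over all strings. In particular, $\Phi$ is exact and faithful on $\md U$.

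$(3)$ For a junction $w$ we have $\Phi P_w=Z-P_w$. For a long string $\sigma$ and a $\Pi_\sigma$-module $F$ with dimension vector $f$,
\begin{equation}\label{trail}
\Phi\Ind_\sigma F\cong\Ind_\sigma\nu F\oplus(W_\sigma^-)^{f_1}\oplus(W_\sigma^+)^{f_\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Let $i$ be a vertex off $\sigma$ or an end of $\sigma$, and let $w$ be the end of $\sigma$ nearest to $i$. Every segment from $i$ to $\sigma$ contains the junction $w$. Lemma \ref{U}(1) therefore gives $e_iUe_\sigma=\gamma_{iw}\Pi_\sigma\cong e_w\Pi_\sigma$. Hence $Ue_\sigma$ is a projective right $\Pi_\sigma$-module. By symmetry, $e_\sigma U$ is a projective left $\Pi_\sigma$-module.

Let $\sigma\ne\sigma'$, and let $w$ and $w'$ be their ends nearest to each other. The same lemma gives a bimodule isomorphism $e_\sigma Ue_{\sigma'}\cong\Pi_\sigma e_w\otimes_\C e_{w'}\Pi_{\sigma'}$. Thus
\begin{equation}\label{cross}
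\Res_{\sigma'}\Ind_\sigma F\cong(e_{w'}\Pi_{\sigma'})^{\dim Fe_w}.
\end{equation}
This proves (1).

Distribute the arrows and loops of $B_\Gamma$ among the strings. A long string receives its arrows and the loops whose differentials involve them. A short string receives one loop with differential $0$. Each string then has exactly one loop at each of its vertices. Up to signs, $\partial$ is the direct sum over $\sigma$ of the maps obtained from $\Pi\otimes\Pi\to\Pi\otimes V\otimes\Pi$ in \eqref{res} by applying $Ue_\sigma\otimes_{\Pi_\sigma}-\otimes_{\Pi_\sigma}e_\sigma U$. This functor is exact. Lemma \ref{U}(3) now gives
\[
X\cong\bigoplus_\sigma Ue_\sigma\otimes_{\Pi_\sigma}(\Pi_\sigma)_\nu\otimes_{\Pi_\sigma}e_\sigma U,
\]
which proves (2).

If $w'$ is an end of $\sigma'$, then $\Ind_{\sigma'}\nu(e_{w'}\Pi_{\sigma'})$ is the projective at the opposite end. For a short string the two ends coincide. Seen from a fixed junction $w$, every other junction $u$ is the far end of one long string and of $v_u-1$ short strings. The junction $w$ itself is the far end of its $v_w-1$ short strings only. This gives $\Phi P_w=Z-P_w$. Counting in the same way on each side of $\sigma$, and using \eqref{cross}, gives \eqref{trail}.
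\end{proof}

Let $I\subset\Z^n$ be the lattice of vectors with coordinate sum zero. For a long string $\sigma$, let $I_\sigma\subset I$ consist of the vectors supported on $\sigma$. Differences along the edges of $\Gamma$ form a basis of $I$, so $I=\bigoplus_\sigma I_\sigma$.

\begin{prop}\label{spectrum}
$(1)$ Let $\Gamma$ be nodal. Then $\Z^n\subseteq\Delta\subseteq\Delta_\Q=\Q^n=\Q Z\oplus I_\Q$. We have $qZ=(m-1)Z$, and $q$ acts on $I_\sigma$ by reversing $\sigma$. Moreover $\Delta\cap I_\Q=I$.

$(2)$ If $\Gamma$ is not nodal, then $q$ has at least two eigenvalues $\ge2$ on $\Delta_\Q$, counted with multiplicity.
\end{prop}

\begin{proof}
(1) The formula $qP_w=Z-P_w$ gives $qZ=(m-1)Z$. Every indecomposable projective $\Pi(\ell)$-module has $f_1=f_\ell=1$. So \eqref{trail} gives $qP_t=P_{\ell+1-t}+W^-_\sigma+W^+_\sigma$ for $t$ on $\sigma$, and $q$ reverses $I_\sigma$. In particular $A$ is invertible over $\Q$. If $y\in\Delta\cap I_\Q$, then $q^{2a}y\in\Z^n$ for large $a$, and $q^{2a}y=y$.

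(2) Let $z$ be the column vector with all entries $1$. Then $Mz=(v_i)_i$. Since $N_{iw}=1$ for every junction $w$, we get $Az=(m-1)z$.

Some vertex has $v_i=0$ and $d_i\ge3$. So $\Gamma$ has at least three leaves, and $m\ge3$. Let $p$ be the component of that vertex in the subgraph of non-junctions, and let $z_p$ be its indicator vector. The number $m_p$ of edges leaving $p$ is $2+\sum_{l\in p}(d_l-2)\geq3$. The vector $Mz_p$ is the sum of the vectors $\delta_l-\delta_w$ over these edges, where $l\in p$ and $w$ is a junction. For such an edge, $N_{il}-N_{iw}$ equals $1$ if $i\in p$ and $0$ otherwise. Thus $Az_p=(m_p-1)z_p$. The vectors $z$ and $z_p$ are independent, and the nonzero eigenvalues of $A$ are the eigenvalues of $q$ on $\Delta_\Q$.
\end{proof}

\section{Reconstruction for nodal singularities}\label{sec4}

In this section we recover a nodal graph from its singularity category, and then deduce the results announced in the introduction. Until Theorem \ref{main}, $R$ is a nodal singularity with dual graph $\Gamma$.

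Let $\cA=\varinjlim(\md U,\Phi)$. Since $\Phi$ is exact and preserves projectives, $\cA$ is abelian. Its projective objects form the subcategory $\varinjlim(\proj U,\Phi)\simeq\Dsg(R)$, and there are enough of them. So $\cA$ is equivalent to the category of finitely presented contravariant additive functors from $\Dsg(R)$ to abelian groups. In particular, $\cA$ and the action of $q$ on its objects depend only on the additive category $\Dsg(R)$ with its shift.

Let $T$ be the monoid of isomorphism classes of $\cA$. It is a talented monoid by Section \ref{ss:monoid}. The projective objects form an order ideal $T_0\subseteq T$. The group completion $\mathbb K$ of $T$ contains the group completion $\Delta$ of $T_0$.

For an exact sequence $0\to G'\to P\to G\to0$ in $\cA$ with $P$ projective, put
\[
\omega[G]=[G']-[P].
\]
By Schanuel's lemma, this defines an endomorphism $\omega$ of $\mathbb K$. It acts as $-1$ on $\Delta$.

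In the graph of $T$, formula \eqref{trail} says that a non-projective indecomposable $\Ind_\sigma F$ lies on a cycle of length one or two. It also lists the trails that leave this cycle. As in \cite[Lemma 4.2]{DHN}, atoms identify the cycles intrinsically.

Call $G\in\cA$ \emph{atomic} if its class is an atom of $T/T_0$. Consider the equivalence relation on atomic objects generated by the following two conditions: $G$ and $G'$ give the same atom, or $\Ext^1_\cA(G,G')\ne0$. Its classes are called \emph{blocks}.

\begin{lemma}\label{atoms}
The monoid $T/T_0$ is freely generated by the classes of the objects $\Ind_\sigma F$, where $\sigma$ is a long string and $F$ is a non-projective indecomposable $\Pi_\sigma$-module. Two atomic objects lie in the same block if and only if their atoms belong to the same string.
\end{lemma}

\begin{proof}
The monoid $T/T_0$ is the direct limit along $\Phi$ of the free monoid on the non-projective indecomposable $U$-modules. The functor $\Ind_\sigma$ is fully faithful. By Lemma \ref{phi}(1), the listed modules are non-projective, indecomposable and pairwise non-isomorphic. Short strings contribute only projectives. By Lemma \ref{phi}(2), $\Phi$ maps the whole free monoid into the submonoid generated by the listed modules. By \eqref{trail}, it permutes the generators of that submonoid. This proves the first claim.

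Next, $\Ext^1_\cA$ is the direct limit of the groups $\Ext^1_U$, and adjunction gives
\[
\Ext^1_U(\Ind_\sigma F,G)=\Ext^1_{\Pi_\sigma}(F,\Res_\sigma G).
\]
The algebra $\Pi_\sigma$ is self-injective. So this group vanishes if $G$ is projective or is induced from another string. Together with \eqref{trail}, this shows that $\Ext^1_\cA$ between atomic objects depends only on their atoms, and is zero for different strings.

For one string, the transition maps are induced by the autoequivalence $\nu$. Hence $\Ext^1_\cA(\Ind_\sigma F,\Ind_\sigma F')=\Ext^1_{\Pi_\sigma}(F,F')$. Every non-projective $F$ has a nonzero extension by some simple module. The simple $\Pi_\sigma$-modules are non-projective, and adjacent ones have nonzero extensions. So each long string gives exactly one block.
\end{proof}

Suppose now that $m\ge3$. By Proposition \ref{spectrum},
\[
\Delta_\Q=\ker(q^2-1)\oplus\ker(q-m+1)=I_\Q\oplus\Q Z .
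\]
Let $\pr$ be the projection onto the first summand. For an oriented long string $\sigma$, put
\[
\varepsilon_\sigma=P_1-P_\ell,\qquad\theta_\sigma=\pr(W^-_\sigma-W^+_\sigma)=2\pr(Z^-_\sigma)-\varepsilon_\sigma .
\]
Both change sign when the orientation is reversed. Let $I_\sigma^-\subseteq I_\sigma$ be the lattice of vectors that change sign under reversal of $\sigma$. It contains $\varepsilon_\sigma$ as a primitive vector. Let $C_\ell$ be the Cartan matrix of type $A_\ell$, acting on vectors supported on $\sigma$.

\begin{lemma}\label{count}
Let $G$ run through the block of $\sigma$. Then $(q^2-1)[G]$ and $(\omega^6-1)[G]$ lie in $\Delta$, and the following hold.

$(1)$ The elements $\pr(q^2-1)[G]$ generate the group $\Z\theta_\sigma$.

$(2)$ The elements $(\omega^6-1)[G]$ generate the group $C_\ell I_\sigma^-$. Its saturation in $\Delta$ is $I^-_\sigma$, which has rank $s=\lfloor\ell/2\rfloor$. Its index in $I^-_\sigma$ is $2s+1$ if $\ell$ is even, and $s+1$ if $\ell$ is odd.
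\end{lemma}

\begin{proof}
We have $[G]=[\Ind_\sigma F]+y$ with $y\in\Delta$. Both $\pr(q^2-1)$ and $\omega^6-1$ vanish on $\Delta$. So we may assume that $G=\Ind_\sigma F$. Let $f$ be the dimension vector of $F$.

(1) Applying \eqref{trail} twice gives
\[
(q^2-1)[G]=q(f_1W_\sigma^-+f_\ell W_\sigma^+)+f_\ell W_\sigma^-+f_1W_\sigma^+ .
\]
The $W^\pm_\sigma$ are combinations of the $P_w$ with $w$ a junction, and $qP_w\equiv-P_w$ modulo $Z$. Therefore $\pr(q^2-1)[G]=(f_\ell-f_1)\theta_\sigma$. The simple module at the end $\ell$ gives $\theta_\sigma$ itself.

(2) The sequence \eqref{res} splits as a sequence of left modules. Tensor it with $F$ and apply $\Ind_\sigma$. With $f_0=f_{\ell+1}=0$, we obtain an exact sequence
\[
0\to\Ind_\sigma\nu F\to\bigoplus_tP_t^{f_t}\to\bigoplus_tP_t^{f_{t-1}+f_{t+1}}\to\bigoplus_tP_t^{f_t}\to G\to0 .
\]
Thus $\omega^3[G]=[\Ind_\sigma\nu F]-C_\ell f$. Applying $\omega^3$ once more gives
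\[
(\omega^6-1)[G]=C_\ell(f-\bar f).
\]
The vectors $f-\bar f$ lie in $I_\sigma^-$, and those coming from simple modules generate it. The saturation is $I_\sigma^-$ because $\Delta\cap I_\Q=I$.

Use the basis $P_t-P_{\ell+1-t}$, $1\le t\le s$, of $I^-_\sigma$. If $\ell$ is odd, $C_\ell$ acts by the matrix $C_s$. If $\ell$ is even, it acts by $C_s$ with the last diagonal entry replaced by $3$. The determinants are $s+1$ and $2s+1$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $R$ and $R'$ be rational surface singularities with reduced fundamental cycle, and suppose that $R$ is nodal. The following are equivalent:

$(1)$ $\Dsg(R)$ and $\Dsg(R')$ are equivalent as $\C$-linear triangulated categories;

$(2)$ there is an equivalence of additive categories $\Theta\colon\Dsg(R)\to\Dsg(R')$ with $\Theta\circ[1]\cong[1]\circ\Theta$;

$(3)$ the weighted dual graphs of $R$ and $R'$ are isomorphic.
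\end{theorem}

\begin{proof}
$(3)\Rightarrow(1)$ is Theorem \ref{normal}, and $(1)\Rightarrow(2)$ is clear.

$(2)\Rightarrow(3)$. The equivalence $\Theta$ identifies the two groups $\Delta$ together with the action of $q$. By Proposition \ref{spectrum}, $R'$ is nodal. Then $\Theta$ also identifies the categories $\cA$, and with them $\mathbb K$, $q$, $\omega$ and the blocks. So it suffices to compute $\Gamma$ from these data.

\emph{Step 1: the numbers $n$, $m$ and $\ell(\sigma)$.}
We have $n=\dim\Delta_\Q$, and $m-1$ is the spectral radius of $q$. If $m=2$, there is just one string, so $\Gamma$ is the chain of $n$ vertices of weight $2$. Assume from now on that $m\geq3$.

By Lemma \ref{atoms}, the blocks are indexed by the long strings. By Lemma \ref{count}(2), each block determines the lattice $I_\sigma^-$, its rank $s\ge1$, and an index equal to $2s+1$ or $s+1$. These two numbers are different, so the block determines $\ell(\sigma)$.

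\emph{Step 2: the matrix of trail counts.}
Orient the long strings in any way. They are the edges of a tree on the junctions. So the $\varepsilon_\sigma$ form a basis of the space of vectors in $I_\Q$ supported on junctions. Write
\begin{equation}\label{theta}
\pr(Z_\sigma^-)=\sum_{\sigma'}\kappa_{\sigma\sigma'}\varepsilon_{\sigma'},\qquad\text{so that}\qquad\theta_\sigma=\sum_{\sigma'}(2\kappa_{\sigma\sigma'}-\delta_{\sigma\sigma'})\,\varepsilon_{\sigma'} .
\end{equation}
Define a scalar product on the span of the junctions by $\langle P_w,P_u\rangle=\delta_{wu}/v_w$. Then
\[
\langle Z,\varepsilon_{\sigma'}\rangle=0,\qquad\langle Z^-_\sigma,\varepsilon_{\sigma'}\rangle=\delta_{\sigma\sigma'},
\]
since $\sigma$ is the only long string with ends on both sides of $\sigma$. Pairing the first equation of \eqref{theta} with the $\varepsilon_{\sigma'}$ shows that $\kappa$ is the inverse of the Gram matrix $g=(\langle\varepsilon_\sigma,\varepsilon_{\sigma'}\rangle)$.

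Let $\mu$ be the sum of the $v_w$ on the negative side of $\sigma$, so that $1\le\mu\le m-1$. Then $\pr(Z^-_\sigma)=Z^-_\sigma-\frac{\mu}{m}Z$, and
\begin{equation}\label{pos}
\kappa_{\sigma\sigma}=\langle\pr Z^-_\sigma,\pr Z^-_\sigma\rangle=\frac{\mu(m-\mu)}m\ge\frac{m-1}m>\frac12 .
\end{equation}

Now choose, for each block, a generator of the cyclic group in Lemma \ref{count}(1). It equals $\theta_\sigma$ for one of the two orientations of $\sigma$, and we use that orientation. The subspaces $\Q I^-_{\sigma'}$ are independent, and they are known from Step 1. By \eqref{theta} and \eqref{pos}, the component of $\theta_\sigma$ in $\Q I_\sigma^-$ is a positive multiple of $\varepsilon_\sigma$. So $\varepsilon_\sigma$ is the unique primitive vector of $I_\sigma^-$ on that ray. Equation \eqref{theta} then determines $\kappa$, and hence $g$.

\emph{Step 3: the graph.}
If $\sigma$ has ends $w$ and $u$, then $g_{\sigma\sigma}=1/v_w+1/v_u$. For $\sigma\ne\sigma'$, we have $|g_{\sigma\sigma'}|=1/v_w$ if the two strings share an end $w$, and $g_{\sigma\sigma'}=0$ otherwise.

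If there is no long string, $\Gamma$ is a single vertex of weight $m$. If there is exactly one, then $v_w+v_u=m$ and $1/v_w+1/v_u$ determine the unordered pair $v_w,v_u$.

Suppose there are at least two. In a tree with at least two edges, the maximal sets of pairwise adjacent edges are the stars of the vertices that are not leaves. So the nonzero entries of $g$ determine the tree of junctions, with its edges labelled by the blocks. The off-diagonal entries give $v_w$ at the vertices that are not leaves. Every leaf is adjacent to such a vertex, so the diagonal entries give $v_w$ at the leaves.

In each case, $\Gamma$ is obtained by inserting $\ell(\sigma)-2$ vertices of weight $2$ in each edge $\sigma$, and giving each junction the weight $v_w+d_w$.
\end{proof}

The first consequence solves the reconstruction problem for cyclic quotient surface singularities. It also classifies the algebras $K_{r,a}$ of \cite{KK} up to singular equivalence.

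\begin{cor}\label{cor1}
The following are equivalent:

$(1)$ $\Dsg(R_{r,a})$ and $\Dsg(R_{r',a'})$ are triangle equivalent;

$(2)$ $\Dsg(K_{r,a})$ and $\Dsg(K_{r',a'})$ are triangle equivalent;

$(3)$ $r=r'$ and $a'\equiv a^{\pm1}\pmod r$;

$(4)$ $R_{r,a}\cong R_{r',a'}$.
\end{cor}

\begin{proof}
The equivalence of (1) and (2) follows from $\Dsg(R_{r,a})\simeq\Dsg(K_{r,a})$ \cite{KK}. The dual graph of $R_{r,a}$ is the chain whose weights are the terms of the Hirzebruch--Jung continued fraction $r/a=[\alpha_1,\dots,\alpha_n]$. Every chain with weights $\ge2$ is nodal. Reversing the chain replaces $a$ by its inverse modulo $r$. So Theorem \ref{main} gives $(1)\Rightarrow(3)$. Exchanging $x$ and $y$ gives $(3)\Rightarrow(4)$, and $(4)\Rightarrow(1)$ is clear.
\end{proof}

The next example shows why the functor category is needed.

\begin{example}\label{ex}
We have $61/23=[3,3,8]$ and $61/34=[2,5,7]$. Both singularities have $n=3$ and $m=10$, and both singularity categories have Grothendieck group $\Z/61$. All vertices are junctions, with $v=(2,1,7)$ and $v=(1,3,6)$ respectively. In both cases $A=zv-1$ is a primitive matrix, where $z$ is the column of ones and $v$ is written as a row.

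Let $\delta_2,\delta_3$ be standard basis columns. The first row $v$ takes the values $(10,1,7)$ on the basis $z,\delta_2,\delta_3$. The second takes the values $(10,3,16)$ on the basis $z,\delta_2,\delta_3+z$. The pairs $(1,7)$ and $(3,16)$ lie in one orbit of $GL_2(\Z)$. So the two matrices $A$ are conjugate over $\Z$, and hence shift equivalent \cite[Theorem 7.3.6]{LM}. The monoids of objects of $\Dsg(R_{61,23})$ and $\Dsg(R_{61,34})$ are therefore isomorphic, compatibly with the shift.

The trail counts tell the categories apart. The off-diagonal entry of $g$ has absolute value $1$ in the first case and $1/3$ in the second.
\end{example}

The second consequence is that reconstruction fails for rational surface singularities in general.

\begin{cor}\label{cor2}
Let $d\ge4$. To every set $\Sigma$ of $d$ points of $\mathbb P^1$ one can attach a rational surface singularity $R_\Sigma$ of multiplicity $d+1$, with the following properties. All the categories $\Dsg(R_\Sigma)$ are triangle equivalent, and their dg enhancements are quasi-equivalent. An isomorphism of $\C$-algebras $R_\Sigma\cong R_{\Sigma'}$ can exist only if a M\"obius transformation takes $\Sigma$ to $\Sigma'$. In particular, there is a $(d-3)$-parameter family of pairwise non-isomorphic normal surface singularities with the same singularity category.
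\end{cor}

\begin{proof}
Take a $(-1)$-curve $E\cong\mathbb P^1$ on a smooth projective surface. Blow up the points of $\Sigma\subset E$, and then blow up one general point on each of the $d$ new curves. The strict transforms of $E$ and of these $d$ curves form a star. Its centre has weight $d+1$ and its leaves have weight $2$, so all $v_i=1$.

This configuration is negative definite, and its fundamental cycle is reduced of arithmetic genus zero. By Artin's criteria \cite{Ar1,Ar2}, it contracts to a rational singularity. Let $R_\Sigma$ be the completed local ring. The dual graph does not depend on $\Sigma$, so Theorem \ref{normal} and the remark after it give the equivalences.

An isomorphism $R_\Sigma\cong R_{\Sigma'}$ lifts to the minimal resolutions. It preserves the central curve and the set of points where the other curves meet it. So it induces a M\"obius transformation taking $\Sigma$ to $\Sigma'$.
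\end{proof}

\end{document}
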